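\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\wav}{wav}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\title[Alberti representations and Lipschitz-free spaces]{Independent Alberti representations and linear embeddings of Lipschitz-free spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, among complete metric spaces $M$ of finite Hausdorff dimension, the isomorphism class of the Lipschitz-free space $\F(M)$ determines the largest number of independent Alberti representations that a measure on $M$ can have. More precisely, this number cannot decrease under a linear embedding of $\F(N)$ into $\F(M)$. Here $M$ is an arbitrary complete metric space, and $N$ has finite Hausdorff dimension, or has finite Nagata dimension, or lies in a Banach space with the Radon--Nikod\'ym and bounded approximation properties. As a consequence, $\F(M\times[0,1])$ never embeds into $\F(M)$ when $M$ has finite Hausdorff dimension.
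\end{abstract}

\maketitle

\section{Introduction}

A basic problem about the Lipschitz-free space $\F(M)$ is to decide which geometric features of the metric space $M$ can be recovered from its linear topological structure. The model result is due to Aliaga, Gartland, Petitjean and Proch\'azka \cite{AGPP}. For complete $M$, the space $\F(M)$ fails the Schur property exactly when $M$ contains a \emph{curve fragment}, that is, a bi-Lipschitz copy of a compact subset of $\R$ of positive measure. Thus $\F(M)$ knows whether there is at least one direction along which Lipschitz functions can be differentiated. The problem considered here is whether it also knows how many such directions there are.

In a general metric space, directions are described by the derivations of Weaver \cite{W1}, or by Alberti representations, which decompose a measure into measures carried by curve fragments (see Bate \cite{B}). Schioppa \cite{S} proved that the two descriptions lead to the same notion of independence. We write $\ind(M)$ for the largest number of independent derivations of a nonzero Radon measure on $M$ (Definition~\ref{defder}). It equals $n$ for $\R^n$, but it is also positive on many fractal spaces, and it can be much smaller than the Hausdorff dimension.

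Beyond \cite{AGPP}, the closest results separate one direction from two in Euclidean space. Naor and Schechtman \cite{NS}, using an argument of Kislyakov \cite{Ki}, showed that $\F(\R^2)$ does not embed into $\F(\R)=L^1$. Kania and K\k{a}kol \cite{KK} recently showed that it does not embed into $\F(\R\times\mathbb Z)$ either. Higher values of the index are not separated by these results; even the comparison of $\F(\R^2)$ with $\F(\R^3)$ is listed as open in \cite{A,M}.

We solve the problem for all spaces of finite Hausdorff dimension, with no differentiable, rectifiable or group structure assumed on either side. We attach to each Banach space $\mathcal X$ a number $\wav(\mathcal X)$, which cannot decrease under linear embeddings, and prove that
\begin{equation}\label{intro1}
\wav(\F(M))\le\ind(M)\qquad\text{for every complete metric space }M.
\end{equation}
We prove that equality holds for every complete space $N$ with one of the following properties:
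\begin{itemize}
\item[(a)] $N$ has finite Hausdorff dimension;
\item[(b)] $N$ has finite Nagata dimension;
\item[(c)] $N$ is a subset of a Banach space with the Radon--Nikod\'ym property and the bounded approximation property, such as $\ell^1$ or $L^p$, $1<p<\infty$.
\end{itemize}
For these $N$ and every complete $M$ we obtain (Theorem~\ref{main})
\begin{equation}\label{intro2}
\F(N)\text{ embeds isomorphically into }\F(M)\quad\Longrightarrow\quad\ind(N)\le\ind(M).
\end{equation}
We do not know whether \eqref{intro2} holds with no hypothesis on $N$.

The invariant is modelled on the fact that the divergence of a rapidly oscillating plane wave is negligible when the wave is transversal, and is not negligible when it is longitudinal. A metric space has neither plane waves nor a Fourier transform. We replace them with sums of modulated bumps, whose size varies from place to place. These satisfy a Bessel inequality, as Gabor atoms do, and this makes the transversal waves negligible for most frequencies. For \eqref{intro1} we represent an operator from $L^1$ into $\F(M)$ by a kernel and keep only its infinitesimal part. The use of such kernels goes back to Kalton's work on operators on $L^1$ \cite{Ka}, and the way we insert measurable coefficients resembles the localization principle for $H$-measures of Tartar \cite{T}. To treat noncompact $M$ we use the tightness theorem of Aliaga, No\^us, Petitjean and Proch\'azka \cite{ANPP}.

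The plan is the following. In Section~\ref{sec2} we define both indices and construct the waves (Propositions~\ref{proppadded} and~\ref{propbanach}). In Section~\ref{sec3} we prove \eqref{intro1} and deduce \eqref{intro2}. Section~\ref{sec4} contains the consequences for Hausdorff dimension, Lipschitz dimension and products.

\section{Wave systems in $\F(N)$}\label{sec2}

Scalars are real and balls are closed. We write $\Lip(M)$ for the Lipschitz functions on $M$ and $L(f)$ for the Lipschitz constant of $f$. Given a base point $0\in M$, the space $\F(M)$ is the canonical predual of $\Lip_0(M)=\{f\in\Lip(M):f(0)=0\}$. We put $\langle\gamma,f\rangle:=\langle\gamma,f-f(0)\rangle$ for $\gamma\in\F(M)$ and $f\in\Lip(M)$. Recall that on bounded subsets of $\Lip_0(M)$ the weak$^*$ topology is that of pointwise convergence, that the choice of base point is immaterial, and that $\F(K)\subseteq\F(M)$ isometrically if $0\in K\subseteq M$; see \cite{W2}.

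\begin{Def}\label{defder}
Let $\mu$ be a Borel probability measure on a compact metric space $K$. A \emph{derivation} is a linear map $D:\Lip(K)\to L^\infty(\mu)$ such that:
\begin{itemize}
\item[(D1)] $\|Df\|_\infty\le\|D\|\,L(f)$ for some constant $\|D\|$;
\item[(D2)] $D(fg)=f\,Dg+g\,Df$;
\item[(D3)] if $f_k\to0$ pointwise and $\sup_kL(f_k)<\infty$, then $Df_k\to0$ weak$^*$.
\end{itemize}
The \emph{index} $\ind(M)\in\{0,1,\dots,\infty\}$ of a metric space $M$ is the supremum of those $n$ for which there are a compact set $K\subseteq M$, a probability measure $\mu$ on $K$, derivations $D_1,\dots,D_n$ and functions $\pi_1,\dots,\pi_n\in\Lip(K)$ with
\begin{equation}\label{dual}
D_i\pi_j=\delta_{ij},\qquad 1\le i,j\le n.
\end{equation}
\end{Def}

By \cite{S}, $\ind(M)\ge n$ if and only if some nonzero Radon measure on $M$ has $n$ independent Alberti representations. The proofs below use only Definition~\ref{defder}.

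We need four elementary properties of a derivation $D$. First, (D1), (D2) and polynomial approximation give the chain rule for compositions $G(f_1,\dots,f_m)$ with $G\in C^1(\R^m)$. Second, if $f=0$ on an open set $V$, then $Df=0$ a.e.\ on $V$; apply (D2) to the product of $f$ and $d(\cdot,K\setminus V)$. Third, for $\phi\in L^1(\mu)$ put
\[
\omega_{D,\phi}(\delta):=\sup\Big\{\Big|\int\phi\,Dg\,d\mu\Big|:\ L(g)\le1,\ \|g\|_\infty\le\delta\Big\}.
\]
By (D3), $\omega_{D,\phi}(\delta)\to0$ as $\delta\to0$, and by homogeneity
\begin{equation}\label{modulus}
\Big|\int\phi\,Dg\,d\mu\Big|\le A\,\omega_{D,\phi}(\delta)\qquad\text{if }L(g)\le A,\ \|g\|_\infty\le A\delta.
\end{equation}
Fourth, the functional $f\mapsto\int\phi\,Df\,d\mu$ belongs to $\F(K)$. This follows from (D3) and the Krein--\v Smulian theorem, since $\F(K)$ is separable.

\begin{Def}\label{defwave}
An \emph{$n$-dimensional wave system} in a Banach space $\mathcal X$ is a bounded operator $U:L^1(\lambda;\R^n)\to\mathcal X$, where $\lambda$ is a Borel probability measure on a compact metric space, with the following property. For each unit vector $\theta\in\R^n$ there is a weak$^*$ null sequence $(w_k)$ in $L^\infty(\lambda)$, with $|w_k|\le1$, such that
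\begin{itemize}
\item[(W1)] $\|U(\phi w_ke)\|\to0$ for all $\phi\in L^1(\lambda)$ and all $e\in\theta^\perp$;
\item[(W2)] $\limsup_k\|U(w_k\theta)\|>0$.
\end{itemize}
We denote by $\wav(\mathcal X)$ the supremum of such $n$, and put $\wav(\mathcal X)=0$ if there is none.
\end{Def}

If $T:\mathcal X\to\mathcal Y$ is an isomorphic embedding and $U$ is a wave system, so is $TU$. Hence $\wav(\mathcal X)\le\wav(\mathcal Y)$.

For the rest of this section we fix $K$, $\mu$, $D=(D_1,\dots,D_n)$ and $\pi=(\pi_1,\dots,\pi_n)$ as in \eqref{dual}, and define
\begin{equation}\label{defU}
U:L^1(\mu;\R^n)\to\F(K),\qquad\langle Uv,f\rangle:=\int v\cdot Df\,d\mu.
\end{equation}
Given a unit vector $\theta$ and a unit vector $e\in\theta^\perp$, we write $u:=\theta\cdot\pi$, $X:=\theta\cdot D$ and $Y:=e\cdot D$. Then
\begin{equation}\label{XY}
Xu=1,\qquad Yu=0.
\end{equation}

We say that $\mu$ is \emph{padded} if there is $c\in(0,1)$ with the following property. For every $\delta>0$ there are finitely many nonempty compact sets $E_i\subseteq K$ and numbers $0<s_i\le\delta$ such that the sets $A_i:=\{p\in K:d(p,E_i)\le s_i\}$ are pairwise disjoint and
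\begin{equation}\label{padded}
\diam E_i\le s_i/c,\qquad\sum_i\mu(E_i)\ge c.
\end{equation}

Recall that a space has finite Nagata dimension if there are $m$ and $C$ such that, for each $s>0$, it is covered by $m$ families of sets of diameter at most $Cs$, with distinct members of one family at distance at least $s$ \cite[Prop.~2.5]{LS}.

\begin{Lemma}\label{lempadded}
If $K$ has finite Hausdorff dimension or finite Nagata dimension, then $\mu$ is padded.
\end{Lemma}

\begin{proof}
In the second case take $s=3\delta$ and replace the sets of the cover by their closures. By compactness each family is finite, and one of them covers measure at least $1/m$. Let $E_i$ be its members and $s_i=\delta$.

Now let $\dim_HK<q$. Let $G$ be the set of points $p$ such that
\begin{equation}\label{doubling}
\mu(B(p,10r))\le10^q\mu(B(p,r))
\end{equation}
for arbitrarily small $r>0$. If $p\notin G$, iteration of the opposite inequality shows that $p$ lies in one of the sets
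\[
F_j:=\{p:\mu(B(p,r))\le jr^q\text{ for all }r>0\}.
\]
A subset $S$ of $F_j$ has outer measure at most $j(\diam S)^q$. Since $\mathcal H^q(K)=0$, each $F_j$ is $\mu$-null, so $G$ has full measure.

Apply the $5r$-covering lemma to the balls $B(p,2r)$ for which $p\in G$, $r\le\delta$ and \eqref{doubling} holds. We get countably many disjoint balls $B(p_i,2r_i)$ such that the balls $B(p_i,10r_i)$ cover $G$. Therefore $\sum_i\mu(B(p_i,r_i))\ge10^{-q}$. It suffices to keep finitely many indices and take $E_i=B(p_i,r_i)$, $s_i=r_i$ and $c=10^{-q}/2$.
\end{proof}

\begin{Prop}\label{proppadded}
If $\mu$ is padded, then \eqref{defU} is an $n$-dimensional wave system.
\end{Prop}

\begin{proof}
Fix $\theta$. Given $\delta>0$, take $E_i$, $s_i$ and $A_i$ as in \eqref{padded}. The letter $C$ denotes constants that depend only on $c$, $n$, $D$ and $\pi$. We use repeatedly that $L(\sum_ig_i)\le2\max_iL(g_i)$ if each $g_i$ vanishes outside $A_i$.

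Call a family $h=(h_i)$ of Lipschitz functions \emph{$B$-admissible} if
\[
h_i=0\text{ outside }A_i,\qquad|h_i|\le B,\qquad L(h_i)\le B/s_i.
\]
The termwise product of two $B$-admissible families is $2B^2$-admissible. For real $\tau$ with $|\tau|\ge1$ put
\[
S_\tau h:=\sum_ih_i\cos\frac{\tau u}{s_i},\qquad R_\tau h:=\sum_i\frac{s_i}{\tau}\,h_i\sin\frac{\tau u}{s_i}.
\]
Since $Xu=1$ and $Xh_i=0$ outside the closed set $A_i$, we have
\begin{equation}\label{primitive}
\|R_\tau h\|_\infty\le B\delta,\qquad L(R_\tau h)\le CB,\qquad\|XR_\tau h-S_\tau h\|_\infty\le\frac{CB}{|\tau|}.
\end{equation}
With $\omega:=\omega_{X,1}$, it follows from \eqref{modulus} that
\begin{equation}\label{oscillation}
\Big|\int S_\tau h\,d\mu\Big|\le CB\Big(\frac1{|\tau|}+\omega(\delta)\Big).
\end{equation}

We deduce a Bessel inequality. Let $J$ be a positive integer, put $\mathcal T:=\{J,2J,\dots,J^2\}$, and assume that $\omega(\delta)\le1/J$. For each $\tau\in\mathcal T$ let $h^\tau$ be any $B$-admissible family. As the sets $A_i$ are disjoint, for $\tau\ne\tau'$ we have
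\[
2\,(S_\tau h^\tau)(S_{\tau'}h^{\tau'})=S_{\tau-\tau'}(h^\tau h^{\tau'})+S_{\tau+\tau'}(h^\tau h^{\tau'}).
\]
By \eqref{oscillation}, the integral of this product is at most $CB^2/J$ in absolute value. There are fewer than $J^2$ such pairs, and each of the $J$ diagonal terms is at most $B^2$. Hence
\begin{equation}\label{bessel}
\Big\|\sum_{\tau\in\mathcal T}S_\tau h^\tau\Big\|_{L^2(\mu)}\le CB\sqrt J.
\end{equation}

Now consider the $2$-admissible families
\[
\chi_i:=\Big(1-\frac{2d(\cdot,E_i)}{s_i}\Big)_+,\qquad\tilde\chi_i:=\min\Big\{1,\Big(2-\frac{2d(\cdot,E_i)}{s_i}\Big)_+\Big\}.
\]
Note that $\tilde\chi_i=1$ on $\supp\chi_i$. Our waves will be among the functions $S_\tau\chi$, which satisfy $|S_\tau\chi|\le1$.

Fix $p_i\in E_i$, a unit vector $e\in\theta^\perp$ and $\phi\in L^2(\mu)$ with $\|\phi\|_2\le1$. If $L(f)\le1$, then $r_i:=f-f(p_i)$ satisfies $|r_i|\le Cs_i$ on $A_i$. So the families $(\chi_ir_i/s_i)$ and $h^f:=(\tilde\chi_ir_i/s_i)$ are $C$-admissible. Put
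\[
G_{\tau,f}:=\sum_i\chi_ir_i\cos\frac{\tau u}{s_i},\qquad H:=\sum_is_i\,Y\chi_i.
\]
Then $\|G_{\tau,f}\|_\infty\le C\delta$ and $L(G_{\tau,f})\le C\tau$. Moreover $\|H\|_\infty\le C$, and $H$ depends neither on $f$ nor on $\tau$. Since $Yu=0$, the product rule gives
\begin{equation}\label{byparts}
(S_\tau\chi)\,Yf=YG_{\tau,f}-H\,S_\tau h^f.
\end{equation}
For each $\tau\in\mathcal T$ choose $f_\tau$ with $L(f_\tau)\le1$ that norms $U(\phi(S_\tau\chi)e)$. Multiply \eqref{byparts}, with $f=f_\tau$, by $\phi$, integrate, and sum over $\tau$. By \eqref{modulus}, the Cauchy--Schwarz inequality and \eqref{bessel},
\begin{equation}\label{average}
\frac1J\sum_{\tau\in\mathcal T}\|U(\phi(S_\tau\chi)e)\|\le CJ^2\omega_{Y,\phi}(\delta)+\frac C{\sqrt J}.
\end{equation}

Let $(\phi_j)$ be dense in the unit ball of $L^2(\mu)$. Let $e_1,\dots,e_{n-1}$ be an orthonormal basis of $\theta^\perp$, and put $Y_l=e_l\cdot D$. Given $k$, take $J=k^4$ and then $\delta=\delta_k\le1/k$ so small that
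\[
\omega(\delta_k)\le J^{-1},\qquad\omega_{Y_l,\phi_j}(\delta_k)\le J^{-5/2}\quad(j\le k,\ l\le n-1).
\]
Summing \eqref{average} over these $j$ and $l$, we find $\tau_k\ge k^4$ such that $w_k:=S_{\tau_k}\chi$ satisfies
\[
\|U(\phi_jw_ke_l)\|\le C/k,\qquad j\le k,\ l\le n-1.
\]
Since $|w_k|\le1$ and the $\phi_j$ span a dense subspace of $L^1(\mu)$, (W1) follows.

Finally let $g_k:=R_{\tau_k}\chi$. By \eqref{primitive}, $g_k\to0$ uniformly, $L(g_k)\le C$ and $\|Xg_k-w_k\|_\infty\to0$. Hence $w_k\to0$ weak$^*$ by (D3). We also have $2w_k^2=\sum_i\chi_i^2+S_{2\tau_k}(\chi^2)$, so \eqref{padded} and \eqref{oscillation} give
\[
\langle U(w_k\theta),g_k\rangle=\int w_k^2\,d\mu+o(1)\ge\frac c2+o(1).
\]
This proves (W2).
\end{proof}

In a Banach space, translations can take over the role of the bumps.

\begin{Prop}\label{propbanach}
If $K$ is contained in a Banach space $E$ with the Radon--Nikod\'ym property and the bounded approximation property, then \eqref{defU} is an $n$-dimensional wave system.
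\end{Prop}

\begin{proof}
Fix $\theta$ and put $w_k:=\cos(ku)$ and $g_k:=k^{-1}\sin(ku)$. Then $w_k=Xg_k\to0$ weak$^*$, and
\[
\langle U(w_k\theta),g_k\rangle=\frac12\int(1+w_{2k})\,d\mu\to\frac12.
\]
So (W2) holds. It is enough to prove (W1) for $|\phi|\le1$ and $|e|=1$.

The inclusion $K\subseteq E$ linearizes to an operator $\beta:\F(K)\to E$ with $\ell(\beta\gamma)=\langle\gamma,\ell\rangle$ for $\ell\in E^*$. By the Radon--Nikod\'ym property, the operator $\psi\mapsto\beta U(\psi e)$ on $L^1(\mu)$ has a bounded Bochner measurable density $\xi:K\to E$. Thus $Y\ell=\ell\circ\xi$ for all $\ell\in E^*$.

Call $f$ \emph{cylindrical} if $f=F\circ P$, where $P$ is a bounded finite rank operator on $E$ and $F$ is a Lipschitz $C^1$ function on its range. By the chain rule, $Yf(p)=df(p)\,\xi(p)$ a.e.\ for such $f$. Let $b$ be a constant for the bounded approximation property. Every $1$-Lipschitz function on $K$ is a uniform limit on $K$ of cylindrical functions that are $b$-Lipschitz on $E$. Indeed, extend it to $E$, compose with a $P$ close to the identity on $K$, and mollify on the range of $P$. So, up to the factor $b$, the norm of $\F(K)$ is computed on cylindrical functions that are $1$-Lipschitz on $E$. Let $f$ be one of them.

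Fix a Borel set $Q\subseteq K$, a vector $a\in E$ and $\varepsilon>0$. With $s=1/(\varepsilon k)$ put
\[
f_s:=\int_0^1f(\cdot+tsa)\,dt,\qquad h:=df_s(\cdot)\,a=\frac{f(\cdot+sa)-f}{s}.
\]
Then $f_s$ is cylindrical and $1$-Lipschitz, and $|f-f_s|\le s\|a\|$. Also $|h|\le\|a\|$, $L(h)\le2/s$ and $|Yf_s-h|\le\|\xi-a\|$. By \eqref{XY},
\[
w_kYf=Y\big((f-f_s)w_k\big)+X(hg_k)-g_kXh+w_k(Yf_s-h).
\]
As $k\to\infty$, the functions $(f-f_s)w_k$ and $hg_k$ tend to $0$ uniformly and have bounded Lipschitz constants, with bounds independent of $f$. Moreover $|g_kXh|\le2\varepsilon\|X\|$. By \eqref{modulus}, and since $\varepsilon$ is arbitrary,
\[
\limsup_k\|U(1_Q\phi w_ke)\|\le b\int_Q\|\xi-a\|\,d\mu.
\]
Sum over the sets $Q$ of a finite partition of $K$, each with its own vector $a$. The right-hand side can then be made arbitrarily small, because $\xi$ is an $L^1$-limit of simple functions.
\end{proof}

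\section{Invariance of the index}\label{sec3}

In this section $M$ is an arbitrary complete metric space with at least two points. We fix a Borel probability measure $\lambda$ on a compact metric space $\Omega$ and a bounded operator $U:L^1(\lambda;\R^n)\to\F(M)$.

Let $Z$ be the Stone--\v Cech compactification of the discrete set $\widetilde M:=\{(p,q)\in M^2:p\ne q\}$. We identify bounded functions on $\widetilde M$ with continuous functions on $Z$. The de Leeuw map
\[
\Phi:\Lip(M)\to C(Z),\qquad\Phi f(p,q):=\frac{f(p)-f(q)}{d(p,q)},
\]
satisfies $\|\Phi f\|_\infty=L(f)$.

\begin{Lemma}\label{lemkernel}
There is an $\R^n$-valued Radon measure $m$ on $\Omega\times Z$ such that the first marginal of $|m|$ is absolutely continuous with respect to $\lambda$ and
\begin{equation}\label{kernel}
\langle Uv,f\rangle=\int\Phi f(z)\,v(x)\cdot dm(x,z)
\end{equation}
for all bounded Borel maps $v:\Omega\to\R^n$ and all $f\in\Lip(M)$.
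\end{Lemma}

\begin{proof}
Working with each coordinate separately, we may assume $n=1$. Since $L^\infty(\lambda)$ is an injective Banach space, there is an operator $S:C(Z)\to L^\infty(\lambda)$ with $S\Phi f=U^*f$ and $\|S\|\le\|U\|$. For a finite sum $H(x,z)=\sum_l\phi_l(x)g_l(z)$, with $g_l\in C(Z)$ and $\phi_l$ simple, integration over each set on which all the $\phi_l$ are constant gives
\begin{equation}\label{tensor}
\Big|\sum_l\int\phi_l\,Sg_l\,d\lambda\Big|\le\|U\|\int\sup_{z\in Z}|H(x,z)|\,d\lambda(x).
\end{equation}
By uniform approximation the same holds for continuous $\phi_l$. Hence $H\mapsto\sum_l\int\phi_l\,Sg_l\,d\lambda$ is well defined and extends to a functional on $C(\Omega\times Z)$, still bounded by the right-hand side of \eqref{tensor}. Let $m$ be its representing measure. The bound shows that the first marginal of $|m|$ is at most $\|U\|\lambda$. Formula \eqref{kernel} holds for continuous $v$, and both sides are continuous in $v$ for the norm of $L^1(\lambda)$.
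\end{proof}

Fix a nonempty compact set $K\subseteq M$. A \emph{test sequence} for $K$ is a sequence $(g_k)$ of bounded Lipschitz functions on $M$ such that, for some $\delta_k\to0$,
\[
\sup_kL(g_k)<\infty,\qquad\|g_k\|_\infty\to0,\qquad g_k=0\text{ on }\{d(\cdot,K)>\delta_k\}.
\]
If $\psi$ is bounded and Lipschitz, then $(\psi g_k)$ is again a test sequence. We also note that
\begin{equation}\label{extension}
\parbox{0.82\textwidth}{if $h_k\in\Lip(K)$, $L(h_k)\le A$ and $h_k\to0$ pointwise, then the $h_k$ extend to a test sequence with $L(g_k)\le A$.}
\end{equation}
Indeed, the convergence is uniform, so $\|h_k\|_\infty\le A\delta_k$ with $\delta_k\to0$. Take an $A$-Lipschitz extension of $h_k$ and truncate it between $\pm A(\delta_k-d(\cdot,K))_+$.

\begin{Lemma}\label{lemdelta}
There are a finite Borel measure $\Lambda$ on $\Omega\times K$, with first marginal absolutely continuous with respect to $\lambda$, and a linear map $\Delta:\Lip(M)\to L^\infty(\Lambda;\R^n)$ with the following properties. Points of $\Omega\times K$ are denoted by $(x,y)$.
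\begin{itemize}
\item[(i)] $|\Delta f|\le L(f)$, and $\Delta(fg)=f(y)\Delta g+g(y)\Delta f$ for bounded $f,g$.
\item[(ii)] If $(g_k)$ is a test sequence and $(v_k)$ is bounded in $L^\infty(\lambda;\R^n)$, then
\[
\langle Uv_k,g_k\rangle-\int v_k(x)\cdot\Delta g_k\,d\Lambda\to0.
\]
\item[(iii)] Let $(w_k)$ be bounded in $L^\infty(\lambda)$ and $e\in\R^n$. Suppose that $\langle U(\phi w_ke),g_k\rangle\to0$ for all $\phi\in C(\Omega)$ and all test sequences. Then $w_k(x)\,e\cdot\Delta g_k\to0$ weak$^*$ in $L^\infty(\Lambda)$ for every test sequence.
\item[(iv)] $\Delta f$ depends only on $f|_K$, and the induced map on $\Lip(K)$ satisfies {\rm(D3)}.
\end{itemize}
\end{Lemma}

\begin{proof}
Put $\varrho(p,q):=\min\{1,d(p,K)+d(p,q)\}$ and $Z_K:=\{z\in Z:\varrho(z)=0\}$. Choose for each $p\in M$ a nearest point $r(p)\in K$. The map $(p,q)\mapsto r(p)$ extends to a continuous map $\rho:Z\to K$. Let $\Lambda$ be the image under $(x,z)\mapsto(x,\rho(z))$ of the restriction of $|m|$ to $\Omega\times Z_K$. Define $\Delta f$, through the Radon--Nikod\'ym theorem, by
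\[
\int H\,\Delta f\,d\Lambda=\int_{\Omega\times Z_K}H(x,\rho(z))\,\Phi f(z)\,dm(x,z)
\]
for all bounded Borel functions $H$ on $\Omega\times K$.

(i) The bound is clear. On $\widetilde M$ we have $\Phi(fg)=f(p)\Phi g+g(q)\Phi f$. For bounded $f$ and $g$, the differences $|f(p)-f(r(p))|$ and $|g(q)-g(r(p))|$ are at most a constant times $\varrho(p,q)$. Hence $\Phi(fg)=(f\circ\rho)\Phi g+(g\circ\rho)\Phi f$ on $Z_K$, which gives the product rule.

(ii) Suppose that $\varrho(p,q)>\varepsilon$. Then either $d(p,q)\ge\varepsilon/4$, or both $p$ and $q$ are at distance greater than $\varepsilon/2$ from $K$. So $|\Phi g_k(p,q)|\le8\|g_k\|_\infty/\varepsilon$ as soon as $\delta_k<\varepsilon/2$. By density this bound holds on the open set $\{\varrho>\varepsilon\}$ of $Z$. Thus $\Phi g_k\to0$ boundedly and pointwise on $Z\setminus Z_K$. Now use \eqref{kernel} and dominated convergence.

(iii) Let $\psi$ be bounded and Lipschitz on $M$. By (i), $\Delta(\psi g_k)-\psi(y)\Delta g_k\to0$ uniformly. The hypothesis and (ii), applied to the test sequence $(\psi g_k)$, give
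\[
\int\phi(x)\psi(y)\,w_k(x)\,e\cdot\Delta g_k\,d\Lambda\to0.
\]
The products $\phi(x)\psi(y)$ span a dense subspace of $L^1(\Lambda)$, and the sequence $w_k\,e\cdot\Delta g_k$ is bounded.

(iv) The hypothesis of (iii) holds for $w_k=1$ and any $e$, because $U(\phi e)$ is a fixed element of $\F(M)$. Therefore $\Delta g_k\to0$ weak$^*$ for every test sequence.

Let $f$ vanish on $K$, and let $g_k$ be the truncation of $f$ between $\pm L(f)(1/k-d(\cdot,K))_+$. This is a test sequence, and $g_k=f$ where $d(\cdot,K)\le1/(2k)$. So $\Phi g_k=\Phi f$ on $\{\varrho<1/(2k)\}\supseteq Z_K$. Hence $\Delta f=\Delta g_k$ for all $k$, and therefore $\Delta f=0$. Property (D3) now follows from \eqref{extension}.
\end{proof}

\begin{Lemma}\label{lemnormal}
If $\ind(M)<n$, there is a Borel field of unit vectors $\nu:\Omega\times K\to\R^n$ such that, for every $f\in\Lip(M)$, we have $\nu\cdot\Delta f=0$ $\Lambda$-a.e.
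\end{Lemma}

\begin{proof}
We regard $\Delta$ as a map on $\Lip(K)$. For a countable set $\mathcal C\subseteq\Lip(K)$, fix Borel representatives and let $V_{\mathcal C}(x,y)\subseteq\R^n$ be the span of the vectors $\Delta f(x,y)$, $f\in\mathcal C$. Taking the union of a maximizing sequence, we find $\mathcal C$ for which $\int\dim V_{\mathcal C}\,d\Lambda$ is maximal. Then $\Delta f\in V_{\mathcal C}$ a.e.\ for every $f$.

Suppose that $V_{\mathcal C}=\R^n$ on a set of positive measure. Then there are $\pi_1,\dots,\pi_n\in\mathcal C$, a Borel set $Q$ with $\Lambda(Q)>0$, and bounded Borel maps $h_i:Q\to\R^n$ with $h_i\cdot\Delta\pi_j=\delta_{ij}$ on $Q$. Let $\mu$ be the second marginal of the probability measure $\Lambda(Q)^{-1}\Lambda|_Q$. Define $D_if\in L^\infty(\mu)$ by
\[
\int\psi\,D_if\,d\mu=\frac1{\Lambda(Q)}\int_Q\psi(y)\,h_i\cdot\Delta f\,d\Lambda,\qquad\psi\in L^1(\mu).
\]
By Lemma~\ref{lemdelta}(i) and (iv), the $D_i$ are derivations, and they satisfy \eqref{dual}. This contradicts $\ind(M)<n$.

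So $V_{\mathcal C}\ne\R^n$ a.e. Let $\nu$ be the first nonzero projection onto $V_{\mathcal C}^\perp$ of a vector of the canonical basis, normalized.
\end{proof}

We shall use the following result \cite[Thm.~2.3]{ANPP}: \emph{if $M$ is complete and $W\subseteq\F(M)$ is weakly compact, then for every $\varepsilon>0$ there is a compact set $K\subseteq M$ with $W\subseteq\F(K)+\varepsilon B_{\F(M)}$.}

\begin{Prop}\label{propupper}
For every complete metric space $M$ we have $\wav(\F(M))\le\ind(M)$.
\end{Prop}

\begin{proof}
Suppose that $U$ is an $n$-dimensional wave system in $\F(M)$ and that $\ind(M)<n$. The set $W:=\{Uv:|v|\le1\}$ is weakly compact, since the unit ball of $L^\infty(\lambda;\R^n)$ is weakly compact in $L^1(\lambda;\R^n)$. Choose compact sets $K_j\ni0$ with
\begin{equation}\label{tight}
W\subseteq\F(K_j)+j^{-1}B_{\F(M)}.
\end{equation}
Let $\Lambda_j$, $\Delta_j$ and $\nu_j$ be given by Lemmas~\ref{lemdelta} and~\ref{lemnormal} for $K_j$. By Fubini's theorem, almost every unit vector $\theta$ satisfies
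\begin{equation}\label{generic}
\theta\cdot\nu_j\ne0\quad\Lambda_j\text{-a.e., for all }j.
\end{equation}
Fix such a $\theta$, and take the corresponding sequence $(w_k)$ from Definition~\ref{defwave}. The vectors $\gamma_k:=U(w_k\theta)$ lie in $W$ and tend weakly to $0$.

We claim that, for every $j$ and every test sequence $(g_k)$ for $K_j$,
\begin{equation}\label{claim}
\langle\gamma_k,g_k\rangle\to0.
\end{equation}
We drop the index $j$. Let $e_1,\dots,e_{n-1}$ be an orthonormal basis of $\theta^\perp$. By (W1) and Lemma~\ref{lemdelta}(iii), $w_k\,e_l\cdot\Delta g_k\to0$ weak$^*$ for each $l$. Since $\nu\cdot\Delta g_k=0$,
\[
(\theta\cdot\nu)\,w_k\,\theta\cdot\Delta g_k=-\sum_{l=1}^{n-1}(e_l\cdot\nu)\,w_k\,e_l\cdot\Delta g_k\to0\qquad\text{weak}^*.
\]
By \eqref{generic}, $(\theta\cdot\nu)L^1(\Lambda)$ is dense in $L^1(\Lambda)$. So the bounded sequence $w_k\,\theta\cdot\Delta g_k$ is weak$^*$ null, and Lemma~\ref{lemdelta}(ii) gives \eqref{claim}. The claim also holds along subsequences, because the missing $g_k$ can be taken to be $0$.

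By (W2) we may pass to a subsequence along which $\langle\gamma_k,f_k\rangle\ge a>0$, where $L(f_k)\le1$ and $f_k(0)=0$. Fix $j>4/a$. By the Arzel\`a--Ascoli theorem we may assume that $f_k$ converges uniformly on $K_j$. Extend the limit to a $1$-Lipschitz function $f$ on $M$. By \eqref{extension}, the functions $(f_k-f)|_{K_j}$ extend to a test sequence with $L(g_k)\le2$. Now $f_k-f-g_k$ is $4$-Lipschitz and vanishes on $K_j$, so \eqref{tight} yields
\[
a\le\langle\gamma_k,f_k\rangle\le\frac4j+\langle\gamma_k,f\rangle+\langle\gamma_k,g_k\rangle.
\]
The last two terms tend to $0$, which contradicts $j>4/a$.
\end{proof}

We can now put both halves together.

\begin{Th}\label{main}
Let $N$ be a complete metric space that has finite Hausdorff dimension, or has finite Nagata dimension, or is a subset of a Banach space with the Radon--Nikod\'ym and bounded approximation properties. Then
\[
\wav(\F(N))=\ind(N).
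\]
If $M$ is any complete metric space and $\F(N)$ is isomorphic to a subspace of $\F(M)$, then $\ind(N)\le\ind(M)$. In particular, two such spaces $N$ with isomorphic free spaces have the same index.
\end{Th}

\begin{proof}
Each hypothesis passes to compact subsets $K$ of $N$, and $\F(K)$ embeds isometrically into $\F(N)$. So Lemma~\ref{lempadded} and Propositions~\ref{proppadded} and~\ref{propbanach} give $\ind(N)\le\wav(\F(N))$. Proposition~\ref{propupper} gives the opposite inequality. If $\F(N)$ embeds into $\F(M)$, then
\[
\ind(N)=\wav(\F(N))\le\wav(\F(M))\le\ind(M).\qedhere
\]
\end{proof}

\section{Dimension and products}\label{sec4}

To apply Theorem~\ref{main} we need estimates for the index. Following Cheeger and Kleiner \cite{CK}, a Lipschitz map $\sigma:M\to\R^m$ is \emph{Lipschitz light} if there is $C$ with the following property: whenever $S\subseteq\R^m$ has diameter at most $s$, every $s$-component of $\sigma^{-1}(S)$ has diameter at most $Cs$. Here two points lie in the same $s$-component of a set if they are joined in it by a finite chain with steps at most $s$. The least $m$ for which such a map exists is the \emph{Lipschitz dimension} $\dim_LM$.

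Part (i) of the next proposition is known (see \cite{DMR}), and part (ii) is analogous to a result of David for differentiability spaces \cite{D}. We include the short proofs.

\begin{Prop}\label{propindex}
Let $M$ and $N$ be nonempty metric spaces.
\begin{itemize}
\item[(i)] If $\ind(M)\ge n\ge1$, then some Lipschitz map $M\to\R^n$ sends a compact set onto a set of positive measure. In particular, $\ind(M)\le\dim_HM$.
\item[(ii)] $\ind(M)\le\dim_LM$.
\item[(iii)] $\ind(M\times N)\ge\ind(M)+\ind(N)$.
\item[(iv)] If $M$ contains a curve fragment, then $\ind(M)\ge1$.
\end{itemize}
\end{Prop}

\begin{proof}
(i) Take $K,\mu,D_i,\pi$ as in \eqref{dual}, and let $\eta:=\pi_\#\mu$. The functional $G\mapsto\int D_i(G\circ\pi)\,d\mu$ belongs to $\F(\R^n)$, by (D3). The gradient is a weak$^*$ continuous isometry of $\Lip_0(\R^n)$ into $L^\infty(\R^n;\R^n)$, so this functional has the form $G\mapsto\int v_i\cdot\nabla G\,dx$ with $v_i\in L^1$. For $G\in C_c^\infty$ it equals $\int\partial_iG\,d\eta$, by the chain rule.

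Hence the matrix-valued measure $\eta I-V\,dx$, where $V$ has rows $v_i$, is divergence free. By the theorem of De Philippis and Rindler \cite[Thm.~1.1]{DR}, the polar of the singular part of a divergence free $n\times n$ matrix-valued measure has rank less than $n$. Here the singular part is $\eta^sI$, so $\eta^s=0$. Thus $\pi(K)$ has positive measure, and it remains to extend $\pi$ to $M$.

(ii) Let $\sigma:M\to\R^m$ be Lipschitz light, and suppose that \eqref{dual} holds with $n=m+1$. Choose a Borel field of unit vectors $a:K\to\R^{m+1}$ such that the derivation $Y:=a\cdot D$ annihilates the components of $\sigma$. Since $Y\pi_j=a_j$, we have $Y\ne0$.

Let $(\beta_j)$ be a smooth partition of unity on $\R^m$ with $\diam\supp\beta_j\le s$, $L(\beta_j)\le C/s$ and overlap at most $C$. For each $j$ and each $s$-component $P$ of $K\cap\sigma^{-1}(\supp\beta_j)$, let $\psi:=1_P\,(\beta_j\circ\sigma)$. For fixed $j$ these components are compact and more than $s$ apart. So $L(\psi)\le C/s$, and $\psi$ coincides locally with $\beta_j\circ\sigma$ or with $0$. Hence $Y\psi=0$.

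The nonzero functions $\psi$ form a finite partition of unity on $K$, with overlap at most $C$ and supports of diameter at most $Cs$. Pick $p_\psi\in\supp\psi$. For $f\in\Lip(K)$, the function
\[
g_s:=f-\sum_\psi f(p_\psi)\,\psi=\sum_\psi\psi\,(f-f(p_\psi))
\]
satisfies $Yg_s=Yf$, $\|g_s\|_\infty\le CsL(f)$ and $L(g_s)\le CL(f)$. Letting $s\to0$, (D3) gives $Yf=0$ for all $f$, a contradiction.

(iii) Use the product of the two measures, and let each derivation act in its own variable. This is well defined because $q\mapsto D[f(\cdot,q)]$ is weak$^*$ continuous, and (D3) follows from dominated convergence.

(iv) Transport normalized Lebesgue measure and the ordinary derivative to the fragment.
\end{proof}

Since $\ind(\R^n)=n$, Theorem~\ref{main} and Proposition~\ref{propindex} give the following.

\begin{Cor}\label{cordim}
Let $M$ be any complete metric space such that $\F(\R^n)$ is isomorphic to a subspace of $\F(M)$. Then $\ind(M)\ge n$. In particular $\mathcal H^n(M)>0$ and $\dim_LM\ge n$.
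\end{Cor}

Taking $M=\R^m$ settles in passing the Euclidean question of \cite{A,M}. The bound on $\dim_LM$ applies where Hausdorff dimension gives no information. Metric trees and the Laakso-type spaces of \cite{CK} have Lipschitz dimension one, and $\dim_L$ is subadditive under products \cite{D}. So $\F(\R^{n+1})$ does not embed into the free space over a product of $n$ complete spaces of this kind, however large their Hausdorff dimensions are.

The last result uses Theorem~\ref{main} with a general space on both sides.

\begin{Cor}\label{corprod}
Let $M$ be a nonempty complete metric space.
\begin{itemize}
\item[(i)] If $\dim_HM<\infty$, then $\F(M\times[0,1])$ is not isomorphic to a subspace of $\F(M)$.
\item[(ii)] If $M$ is doubling and contains a curve fragment, then $\F(M^k)$ is isomorphic to a subspace of $\F(M^l)$ if and only if $k\le l$.
\end{itemize}
\end{Cor}

\begin{proof}
(i) The space $M\times[0,1]$ has finite Hausdorff dimension. By Proposition~\ref{propindex}, $\ind(M)$ is finite and $\ind(M\times[0,1])\ge\ind(M)+1$. Apply Theorem~\ref{main}.

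(ii) Each $M^k$ is doubling, so it has finite Hausdorff dimension. By Proposition~\ref{propindex}, the numbers $\ind(M^k)$ are finite and strictly increasing in $k$. Theorem~\ref{main} therefore excludes an embedding when $k>l$. If $k\le l$, then $M^k$ is isometric to a subset of $M^l$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A} R.~J. Aliaga, \emph{Lipschitz-free spaces and purely 1-unrectifiable metric spaces}, arXiv:2606.02918.

\bibitem{AGPP} R.~J. Aliaga, C.~Gartland, C.~Petitjean, A.~Proch\'azka, \emph{Purely 1-unrectifiable metric spaces and locally flat Lipschitz functions}, Trans. Amer. Math. Soc. \textbf{375} (2022), 3529--3567.

\bibitem{ANPP} R.~J. Aliaga, C.~No\^us, C.~Petitjean, A.~Proch\'azka, \emph{Compact reduction in Lipschitz-free spaces}, Studia Math. \textbf{260} (2021), 341--359.

\bibitem{B} D.~Bate, \emph{Structure of measures in Lipschitz differentiability spaces}, J. Amer. Math. Soc. \textbf{28} (2015), 421--482.

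\bibitem{CK} J.~Cheeger, B.~Kleiner, \emph{Realization of metric spaces as inverse limits, and bilipschitz embedding in $L_1$}, Geom. Funct. Anal. \textbf{23} (2013), 96--133.

\bibitem{D} G.~C. David, \emph{On the Lipschitz dimension of Cheeger--Kleiner}, Fund. Math. \textbf{253} (2021), 317--358.

\bibitem{DMR} G.~De Philippis, A.~Marchese, F.~Rindler, \emph{On a conjecture of Cheeger}, in: Measure Theory in Non-Smooth Spaces, De Gruyter, 2017, 145--155.

\bibitem{DR} G.~De Philippis, F.~Rindler, \emph{On the structure of $\mathcal A$-free measures and applications}, Ann. of Math. \textbf{184} (2016), 1017--1039.

\bibitem{Ka} N.~J. Kalton, \emph{The endomorphisms of $L_p$ $(0\le p\le1)$}, Indiana Univ. Math. J. \textbf{27} (1978), 353--381.

\bibitem{KK} T.~Kania, J.~K\k{a}kol, \emph{Kwapie\'n's property (K) in Lipschitz-free spaces}, arXiv:2610.36194.

\bibitem{Ki} S.~V. Kislyakov, \emph{Sobolev imbedding operators and the nonisomorphism of certain Banach spaces}, Funct. Anal. Appl. \textbf{9} (1975), 290--294.

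\bibitem{LS} U.~Lang, T.~Schlichenmaier, \emph{Nagata dimension, quasisymmetric embeddings, and Lipschitz extensions}, Int. Math. Res. Not. (2005), no.~58, 3625--3655.

\bibitem{M} F.~Mason, \emph{The Dunford--Pettis property for Lipschitz-free spaces over $\R^n$}, arXiv:2609.28842.

\bibitem{NS} A.~Naor, G.~Schechtman, \emph{Planar earthmover is not in $L_1$}, SIAM J. Comput. \textbf{37} (2007), 804--826.

\bibitem{S} A.~Schioppa, \emph{Derivations and Alberti representations}, Adv. Math. \textbf{293} (2016), 436--528.

\bibitem{T} L.~Tartar, \emph{$H$-measures, a new approach for studying homogenisation, oscillations and concentration effects in partial differential equations}, Proc. Roy. Soc. Edinburgh Sect.~A \textbf{115} (1990), 193--230.

\bibitem{W1} N.~Weaver, \emph{Lipschitz algebras and derivations II. Exterior differentiation}, J. Funct. Anal. \textbf{178} (2000), 64--112.

\bibitem{W2} N.~Weaver, \emph{Lipschitz Algebras}, 2nd ed., World Scientific, 2018.

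\end{thebibliography}

\end{document}
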